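\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

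\title{A finiteness theorem for locally trivial 0-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth, projective, geometrically integral variety over a number field $k$, and suppose that its Chow group of 0-cycles of degree $0$ vanishes over every field of cohomological dimension at most $1$. We prove that only finitely many classes of 0-cycles on $X$ are trivial over all completions of $k$, and that their number stays bounded over the finite extensions of $k$. No conjecture and no rational point is assumed. The theorem applies, in every dimension, to iterated fibrations in homogeneous spaces of connected linear algebraic groups over projective spaces or geometrically rational surfaces. For these varieties it reduces the finite generation of $\CH_0(X)$ to a question over local fields.
\end{abstract}

\maketitle

\section{Introduction}

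The Mordell--Weil theorem is expected to extend to 0-cycles: for a smooth, projective, geometrically integral variety $X$ over a number field $k$, the Chow group $\CH_0(X)$ should be finitely generated. When $X$ is rationally connected, this means that the subgroup $A_0(X)$ of classes of degree $0$ should be finite (see \cite[\S 11]{CT11a}). The problem has a local part, which concerns the groups $A_0(X_{k_v})$, and a global part, which is the finiteness of
\[
\Sha_0(X):=\ker\Bigl(\CH_0(X)\longrightarrow\prod_v\CH_0(X_{k_v})\Bigr).
\]
In dimension $2$ both parts were settled by $K$-theoretic methods.

\begin{theorem}[{\cite{Blo81}, \cite{CT83}}]
If $X$ is a smooth, projective, geometrically rational surface over a number field, then $A_0(X)$ is finite.
\end{theorem}

These methods depend on the fact that 0-cycles on a surface have codimension $2$. There are also finiteness theorems for certain fibrations in conics, quadrics and Severi--Brauer varieties over a \emph{curve} \cite{Gro87}, \cite{PS95}, \cite{Fro98}, and vanishing theorems for some projective homogeneous varieties, most recently in \cite{CRH26}. The \emph{image} of $\CH_0(X)$ in the local groups is understood for a much larger class of varieties.

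\begin{theorem}[{\cite[Theorem 1.4]{HW16}}]\label{thm:HW}
Let $X$ be a smooth projective variety over a number field $k$, with a dominant morphism to $\PP^n_k$ whose generic fibre is birational to a homogeneous space of a connected linear algebraic group with connected geometric stabilisers. Then $X$ satisfies Conjecture \textup{(E)} of \cite[\S 1.1]{Wit12}, which describes this image by means of the Brauer--Manin pairing.
\end{theorem}

Conjecture (E) is not a statement about the kernel. We know of no proof in the literature that $\Sha_0(X)$ is finite for the varieties of Theorem \ref{thm:HW}, or even for conic bundles over $\PP^2_k$. In this paper we solve the global part of the problem under a single hypothesis, which does not refer to the arithmetic of $k$.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $X$ be a smooth, projective, geometrically integral variety over a number field $k$. Suppose that $A_0(X_F)=0$ for every field $F\supset k$ with $\cd F\le 1$. Then $\Sha_0(X_L)$ is finite for every finite extension $L/k$, and its order is bounded independently of $L$.
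\end{theorem}

The hypothesis is inherited along many fibrations. It holds for all the varieties of Theorem \ref{thm:HW}, and also for varieties for which Conjecture (E) is open.

\begin{theorem}[Theorem \ref{thm:examples}]\label{intro:examples}
Let $X=X_s\to\dots\to X_0$ be dominant morphisms of smooth, projective, geometrically integral varieties over $k$. Suppose that $X_0$ is a projective space, a geometrically rational surface or a del Pezzo variety, and that each generic fibre is birational to
\begin{enumerate}
\item a homogeneous space of a connected linear algebraic group, with arbitrary stabilisers, or
\item a smooth projective geometrically rational surface, or a del Pezzo variety, which has a 0-cycle of degree $1$.
\end{enumerate}
Then $X$ satisfies the hypothesis of Theorem \ref{intro:main}.
\end{theorem}

We deduce the following results on the full Chow group.

\begin{corollary}[Corollary \ref{cor:MW}]\label{intro:MW}
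Let $X$ be as in Theorem \ref{intro:main}.
\begin{enumerate}
\item The effective 0-cycles of any given degree on $X$ fall into finitely many rational equivalence classes.
\item Let $N\ge1$ kill $A_0(X)$. If $A_0(X_{k_v})/p$ is finite for each prime $p\mid N$ and each place $v\mid p$, then $A_0(X)$ is finite. This is the case if $X$ has smooth, separably rationally connected reduction at the places dividing $N$.
\end{enumerate}
\end{corollary}

We do not prove the local hypothesis in (2) in general, and we do not claim that every rationally connected variety satisfies the hypothesis of Theorem \ref{intro:main}.

The proof treats one prime $p$ at a time. A field can be made to have cohomological dimension at most $1$ by repeatedly taking extensions of degree prime to $p$ and function fields of Severi--Brauer varieties. The generic 0-cycle of degree $0$ on $X$ therefore dies on a finite tower of such extensions. We show that, up to a subgroup of bounded index, locally trivial classes lift to the top of the tower, where they must vanish.

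The bases of the fibrations in the tower are varieties about which we know nothing. Proposition \ref{prop:curve} overcomes this: it realises all the local rational equivalences for finitely many classes on one global curve, which meets the degenerate locus in a bounded number of closed points. On that curve we replace a divisor class by closed points with prescribed local behaviour. This step follows the method of Salberger \cite{Sal88}, extended to curves of positive genus in \cite{CT00} and \cite{Wit12}, with the strong approximation argument of Harpaz and Wittenberg \cite{HW16}.

\section{Preliminaries}

All fields have characteristic $0$. A variety is \emph{nice} if it is smooth, projective and geometrically integral. A curve which is only said to be smooth and projective may be disconnected. If $Z$ is a scheme over a number field $k$ and $v$ is a place of $k$, we write $Z_v:=Z\otimes_kk_v$.

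\begin{definition}
Let $Z$ be a smooth projective scheme over a number field $k$, let $S$ be a finite set of places of $k$, and let $n\ge1$. We put
\[
\CH_0(Z)_{n,S}:=\{z\in\CH_0(Z)\;:\;z\in n\CH_0(Z_v)\text{ for all }v\in S\}.
\]
For a finite extension $L/k$ we apply this to $Z_L$ viewed as a $k$-scheme, so that the condition is imposed at all places of $L$ above $S$.
\end{definition}

\subsection{Chow groups}
Let $X$ be a smooth projective variety over a field $K$. We use the following standard facts.

\begin{itemize}
\item[(C1)] Let $U\subset X$ be open and dense. Then $Z_0(U)\to\CH_0(X)$ is surjective. Its kernel is generated by the cycles $h_*\dv(\varphi)$, where $h:\Gamma\to X$ is a morphism from a smooth projective curve and $\dv(\varphi)$ is supported on $h^{-1}(U)$. This is the moving lemma for the cycle complex, in degrees $0$ and $1$ (see \cite{Blo86} and \cite[Part I, II.3.5]{Lev98}).

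\item[(C2)] Let $W$ be smooth, projective and integral, and let $\gamma\in\CH_0(X_{K(W)})$. Any extension of $\gamma$ to $W\times X$ defines maps $\gamma_*:\CH_0(W_F)\to\CH_0(X_F)$ for all $F\supset K$. They commute with extension of $F$, and by (C1) they depend only on $\gamma$ (compare \cite{BS83}). If $f:W'\to W$ is a dominant morphism of such varieties, then $\gamma_*f_*=(\gamma_{K(W')})_*$. In particular, rational maps act on $\CH_0$, and $\CH_0$ is a stable birational invariant.

\item[(C3)] If $K$ is a local field, then $X(K)\to\CH_0(X)/n$ is locally constant \cite[Lemme 1.8]{Wit12}. We also apply this to points over finite extensions of $K$.

\item[(C4)] Let $\rho:\Gamma'\to\Gamma$ be a finite morphism of degree $e$ of smooth projective curves, and let $M\in\Pic(\Gamma)$ with $\rho^*M$ very ample. A general member of $|\rho^*M|$ is reduced, avoids a given finite set, and maps isomorphically onto a divisor of class $eM$. Indeed, the pairs of distinct points in a fibre of $\rho$ vary in at most one dimension, and containing such a pair is a condition of codimension $2$.
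\end{itemize}

\subsection{Fields of cohomological dimension at most 1}

\begin{definition}
A nice variety $X$ over $K$ has \emph{property} (P) if $\deg:\CH_0(X_F)\to\Z$ is injective for every field $F\supset K$ with $\cd F\le1$. It has \emph{property} (P$^+$) if this map is bijective for every such $F$.
\end{definition}

\begin{remark}\label{rem:arc}
Let $V$ be a smooth integral $K$-variety, let $F\supset K$, and let $x\in V(F)$. Since $F((t))$ has infinite transcendence degree over $F$, there is an $F[[t]]$-point of $V$ with centre $x$ whose generic point maps to the generic point of $V$. Thus $K(V)$ embeds in $\bigcup_jF((t^{1/j}))$, a field with the same absolute Galois group as $F$. We shall specialise Chow groups along such arcs, as in \cite[\S 20.3]{Ful98}.
\end{remark}

\begin{definition}
Let $p$ be a prime. A field extension $E'/E$ is \emph{$p$-elementary} if either it is finite of degree prime to $p$, or $\mu_p\subset E$ and $E'$ is the function field of the Severi--Brauer variety of a symbol algebra $(a,b)$ of degree $p$ over $E$. A \emph{$p$-tower} is a finite succession of $p$-elementary extensions.
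\end{definition}

The next construction is a standard one, going back to Merkurjev \cite{Mer91}. It is applied to del Pezzo surfaces in \cite{CTM04}.

\begin{lemma}\label{lem:tower}
Every field $K$ has an extension $F$ such that $\cd F\le1$, the absolute Galois group of $F$ is a pro-$p$ group, and every finite subset of $F$ lies in a subfield which is a $p$-tower over $K$.
\end{lemma}

\begin{proof}
The last condition is preserved by directed unions. It is also preserved by $p$-elementary extensions, since these are defined by finitely many elements. Put $F_0=K(\mu_p)$. To obtain $F_{j+1}$ from $F_j$, first adjoin the function fields of the Severi--Brauer varieties of all symbol algebras of degree $p$ over $F_j$. Then pass to the fixed field of a Sylow pro-$p$ subgroup of the absolute Galois group. The field $F=\bigcup_jF_j$ satisfies the last two conditions, and all its symbol algebras of degree $p$ are split. By the Merkurjev--Suslin theorem \cite{MS82} we have $H^2(F,\Z/p)=0$, so $\cd F\le1$.
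\end{proof}

\subsection{The generic 0-cycle}\label{sec:generic}
Let $X$ be a nice variety of positive dimension over $K$, and fix an effective 0-cycle $x_0$ on $X$ of degree $q\ge1$. Let $W\to\Sym^qX$ be a projective resolution of singularities which is an isomorphism over the locus of reduced cycles. We denote by
\[
\gamma_X\in A_0(X_{K(W)})
\]
the class of the generic effective 0-cycle of degree $q$, minus $x_0$. The following lemma is what allows us to work without a rational point.

\begin{lemma}\label{lem:lambda}
Let $F\supset K$, let $g:C\to X_F$ be a non-constant morphism from a nice curve over $F$, and let $\delta\in\Pic(C)$ have degree $0$. Then there is $w\in\CH_0(W_F)$ with $\gamma_{X*}w=g_*\delta$ such that, for all $F'\supset F$ and $n\ge1$,
\[
\delta\in q!\,n\Pic(C_{F'})\quad\Longrightarrow\quad w\in n\CH_0(W_{F'}).
\]
\end{lemma}

\begin{proof}
Write $C^{(i)}=\Sym^iC$. Addition of divisors makes $R=\prod_{i\ge0}\CH_0(C^{(i)})\,t^i$ a commutative ring. Let $D$ be an effective divisor of degree $d$. For $i\le d$, pull back the point $D$ by the finite flat map $C^{(i)}\times C^{(d-i)}\to C^{(d)}$ and push it forward to $C^{(i)}$. Call the result $\lambda^i(D)$, and put $\lambda(D)=\sum_{i\le d}\lambda^i(D)t^i\in R^\times$.

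Linear systems are projective spaces, so $\lambda(D)$ depends only on the class of $D$. If $D$ and $D'$ are reduced and disjoint, then $\lambda(D+D')=\lambda(D)\lambda(D')$. Hence $\lambda$ is multiplicative on very ample classes, and it extends from these to a homomorphism $\lambda:\Pic(C)\to R^\times$ which commutes with field extensions. If $\delta=q!\,n\,\varepsilon$ over $F'$, then $\lambda^q(\delta)$ is the coefficient of $t^q$ in
\[
\sum_{j=1}^q\binom{q!\,n}{j}(\lambda(\varepsilon)-1)^j,
\]
and is therefore divisible by $n$.

Let $\sigma:\CH_0(C^{(i)})\to\Pic(C)$ be induced by the universal divisor. Then $(\deg,\sigma)$ is a ring homomorphism $R\to(\Z\oplus\Pic(C))[[t]]$, where $\Pic(C)$ is an ideal of square zero. For $D$ reduced of degree $d$, counting subsets shows that it sends $\lambda(D)$ to
\[
(1+t)^d+t(1+t)^{d-1}D.
\]
This expression is multiplicative in $D$, so the formula holds for all classes. For $\delta$ it gives $\deg\lambda^q(\delta)=0$ and $\sigma\lambda^q(\delta)=(-1)^{q-1}\delta$. Since $g$ is non-constant, it induces a rational map $C^{(q)}\dashrightarrow W_F$. On $\CH_0$, this map followed by $\gamma_{X*}$ is $u\mapsto g_*\sigma(u)-\deg(u)x_0$. We take for $w$ the image of $(-1)^{q-1}\lambda^q(\delta)$.
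\end{proof}

\begin{corollary}\label{cor:generic}
For every $F\supset K$, the map $\gamma_{X*}:\CH_0(W_F)\to A_0(X_F)$ is surjective. The variety $X$ has property \textup{(P)} if and only if $\gamma_X$ vanishes over every extension of $K(W)$ of cohomological dimension at most $1$. In that case a single positive integer kills $A_0(X_F)$ for all $F\supset K$.
\end{corollary}

\begin{proof}
Every 0-cycle is supported on a nice curve in $X_F$ \cite{AK79}, so surjectivity follows from Lemma \ref{lem:lambda}. Property (P) clearly implies the stated vanishing. Conversely, assume the vanishing and let $\cd F\le1$. By Remark \ref{rem:arc}, $\gamma_{X*}$ kills every point of $W$ over a finite extension of $F$, so $A_0(X_F)=0$. Finally, $\gamma_X$ then dies over a finite extension of $K(W)$, so it has finite order.
\end{proof}

\section{Lifting 0-cycles along Severi--Brauer fibrations}

We begin with a local statement. It transfers the divisibility of divisors from a possibly disconnected curve to an open set of complete intersections.

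\begin{lemma}\label{lem:smoothing}
Let $Z$ be a nice variety of dimension $D\ge3$ over a local field $K$, and let $H$ be very ample on $Z$. Let $m,n\ge1$ and $e=n^m$. Let $\Gamma\subset Z$ be a smooth projective curve with $\det N_{\Gamma/Z}\in e\Pic(\Gamma)$. Let $T\subset\Gamma$ be a finite reduced subscheme, and let $\delta_1,\dots,\delta_m$ be divisors supported on $T$ whose classes lie in $n\Pic(\Gamma)$. Consider the affine space
\begin{equation}\label{eq:V}
V=H^0(Z,\mathcal I_T(d_1H))^{D-2}\oplus H^0(Z,\mathcal I_T(d_2H)).
\end{equation}
Suppose that $d_1$ and $d_2$ are multiples of $e$, that $d_1$ is large enough, and that $d_2$ is large enough in terms of $d_1$. Then there is a non-empty open subset of $V(K)$ each of whose elements cuts out a nice curve $C$ with $\delta_1,\dots,\delta_m\in n\Pic(C)$.
\end{lemma}

\begin{proof}
We first construct a singular curve on which the $\delta_i$ are divisible by $n$. For $d_1$ large, $D-2$ general sections of $\mathcal I_\Gamma(d_1H)$ cut out a smooth surface $\Sigma\supset\Gamma$ \cite[Theorem 7]{AK79}. In $\Pic(\Gamma)$ we have
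\[
\cO_\Sigma(\Gamma)|_\Gamma=\det N_{\Gamma/Z}-(D-2)d_1H\in e\Pic(\Gamma).
\]
Hence $(d_2H-\Gamma)|_\Gamma=eM$, where $M$ differs from $(d_2/e)H$ by a class independent of $d_2$.

Write $\delta_i=n\varepsilon_i+\dv(\varphi_i)$ on $\Gamma$. The equations $y_i^n=\varphi_i$ define a cover of $\Gamma$ of degree $e$. Apply (C4) to its normalisation. For $d_2$ large, we get a reduced divisor $E$ of class $eM$, disjoint from $T$ and from the $\varepsilon_i$, such that each $\varphi_i|_E$ is an $n$-th power in $\cO(E)^\times$. By Serre vanishing, for $d_2$ large there is $\Gamma'\in|d_2H-\Gamma|$ on $\Sigma$ with $\Gamma\cap\Gamma'=E$ as schemes, and $C_0=\Gamma+\Gamma'$ is cut out on $\Sigma$ by a section of $d_2H$ on $Z$. So $C_0$ is defined by a point $o\in V(K)$. There is an exact sequence
\[
\cO(E)^\times\longrightarrow\Pic(C_0)\longrightarrow\Pic(\Gamma)\times\Pic(\Gamma').
\]
Up to sign, the class of the Cartier divisor $\delta_i-n\varepsilon_i$ on $C_0$ is the image of $\varphi_i|_E$. Therefore $\delta_i\in n\Pic(C_0)$.

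Let $V^0\subset V$ be the Zariski open neighbourhood of $o$ over which the zero scheme has dimension $1$ and is smooth along $T$. The universal curve $\mathcal C\to V^0$ is proper and flat, and $\delta_i\times V^0$ is a Cartier divisor on it. The class of this divisor in $H^2_{\text{\'et}}(\mathcal C,\mu_n)$ vanishes on $C_0$. By proper base change it vanishes over the henselisation of $V^0$ at $o$. Hence all $m$ classes vanish over an \'etale $V^0$-scheme $V'$ which has a $K$-point above $o$. The image of $V'(K)$ is a neighbourhood of $o$ in $V(K)$. For the curves $C$ in this neighbourhood, the Kummer sequence gives $\delta_i\in n\Pic(C)$. It remains to note that the nice curves form a dense Zariski open subset of $V$, again by \cite{AK79}.
\end{proof}

Given a Severi--Brauer scheme over a variety $U$, we call a point of a $U$-scheme \emph{split} if the Severi--Brauer variety induced over its residue field has a rational point.

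\begin{proposition}\label{prop:curve}
Let $f:Y\to X$ be a morphism of nice varieties over a number field $k$, with $\dim X\ge1$. Let $U\subset X$ be the complement of $r\ge0$ prime divisors, and suppose that $f^{-1}(U)\to U$ is a Severi--Brauer scheme, possibly of relative dimension $0$. Let $z_1,\dots,z_m\in\CH_0(X)_{n,S}$, and suppose that $z_i\in f_*\CH_0(Y_v)$ for all $i$ and all $v\notin S$.

Then there are a nice curve $C$, a non-constant morphism $g:C\to X$, and divisors $\delta_1,\dots,\delta_m$ supported on $C^0=g^{-1}(U)$ with $g_*\delta_i=z_i$, such that
\begin{enumerate}
\item $C\setminus C^0$ consists of at most $r$ closed points;
\item for $v\in S$, each $\delta_i$ lies in $n\Pic(C_v)$;
\item for $v\notin S$, each $\delta_i$ is congruent modulo $n\Pic(C_v)$ to a combination of split closed points of $C^0_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the local equivalences.} Represent the $z_i$ by cycles on $U$. Choose a finite set $S_1\supset S$ such that, for $v\notin S_1$, all points of $U_v$ in their supports are split.

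Let $v\in S_1$, and let $K_v$ be the algebraic closure of $k$ in $k_v$. Every $K_v$-variety with a $k_v$-point has a $K_v$-point. By spreading out and specialising, the hypothesis on $z_i$ at $v$ therefore holds already over $K_v$. Using (C1) on $Y$ and on $X$, we obtain equalities of cycles on $U_{K_v}$,
\begin{equation}\label{eq:relation}
z_i=a_{i,v}+nb_{i,v}+h_*\dv(\varphi_{i,v}).
\end{equation}
Here $a_{i,v}$ is a combination of split points, and it is zero if $v\in S$. The function $\varphi_{i,v}$ is defined on a smooth projective curve $h:\Gamma_{i,v}\to X_{K_v}$, and its divisor lies over $U$.

\emph{Step 2: global marked points.} We construct a finite \'etale $k$-scheme $T$, a morphism $\tau:T\to U$, and cycles $\delta_i\in Z_0(T)$ with $\tau_*\delta_i=z_i$. Start with the union of the supports of the $z_i$, and with $\delta_i=z_i$.

For each $i$, each $v\in S_1$ and each point $Q$ in the support of $\dv(\varphi_{i,v})$, choose a finite extension $L_Q$ of $k$ inside $K_v(Q)$. We require that $L_QK_v=K_v(Q)$ and that the morphism $Q\to U$ factor through $\Spec L_Q$. Add to $T$ two copies $Q^+$ and $Q^-$ of the $U$-scheme $\Spec L_Q$, and add $\operatorname{ord}_Q(\varphi_{i,v})(Q^+-Q^-)$ to $\delta_i$. This does not change $\tau_*\delta_i$. The inclusion $L_Q\subset K_v(Q)$ identifies $Q\otimes_{K_v}k_v$ with one point of $Q^+\otimes_kk_v$. We call this point of $T_v$ \emph{distinguished}.

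Choose a finite set $S_2\supset S_1$ such that all points of $T_v$ are split for $v\notin S_2$. For $v\in S_2\setminus S_1$, equation \eqref{eq:relation} holds with $a_{i,v}=z_i$, $b_{i,v}=0$ and $\Gamma_{i,v}=\emptyset$. From now on we extend all local data to $k_v$.

\emph{Step 3: local curves through the marked points.} For $v\in S_2$ put
\[
\Gamma_v=\bigsqcup_i\Gamma_{i,v}\ \sqcup\bigsqcup_{x\in\tau(T_v)}\PP^1_{k_v(x)}.
\]
Extend $h$ to $\Gamma_v$ by contracting the line indexed by $x$ to the point $x$. We embed $T_v$ in $\Gamma_v$ over $X_v$. Each distinguished point goes to the corresponding point $Q$, and the other points above $x$ go to distinct closed points of $\PP^1_{k_v(x)}$.

Then $\delta_i$ restricts to $\dv(\varphi_{i,v})$ on $\Gamma_{i,v}$, and to $0$ on $\Gamma_{j,v}$ for $j\ne i$. By \eqref{eq:relation}, its restriction to $\PP^1_{k_v(x)}$ has degree over $k_v(x)$ equal to the coefficient of $x$ in $a_{i,v}+nb_{i,v}$. Let $\delta''_{i,v}$ be the part of $\delta_i$ on the lines indexed by the support of $a_{i,v}$. It is a combination of split points, it is zero for $v\in S$, and
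\[
\delta'_{i,v}:=\delta_i-\delta''_{i,v}\in n\Pic(\Gamma_v).
\]

\emph{Step 4: the global curve.} Let $e=n^m$ and let $N\ge3$ be a multiple of $e$. Choose a closed embedding $T\subset\PP^N_k$. Together with $\tau$, it embeds $T$ in $Z=X\times\PP^N$.

For $v\in S_2$, let $\mathcal L=h^*\omega_X\otimes\omega_{\Gamma_v}^{-1}\otimes\mathcal A^{e}$, with $\mathcal A$ sufficiently ample on $\Gamma_v$. Since $N\ge3$, a general choice of $N+1$ sections of $\mathcal L$ with prescribed values on $T_v$ gives an embedding $\Gamma_v\subset\PP^N_{k_v}$ which extends that of $T_v$. Together with $h$, it gives $T_v\subset\Gamma_v\subset Z_v$ with
\[
\det N_{\Gamma_v/Z_v}=\omega_{\Gamma_v}\otimes h^*\omega_X^{-1}\otimes\mathcal L^{N+1}=\mathcal A^e\otimes\mathcal L^N\in e\Pic(\Gamma_v).
\]
Fix a very ample $H$ on $Z$. Choose $d_1$ and then $d_2$ so that Lemma \ref{lem:smoothing} applies to the divisors $\delta'_{i,v}$ for every $v\in S_2$, and so that the sheaves $\mathcal I_T(d_jH)$ are globally generated. The space $V$ of \eqref{eq:V} is defined over $k$, and the lemma provides non-empty open sets $\Omega_v\subset V(k_v)$ for $v\in S_2$.

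Let $B$ be a component of $X\setminus U$. Since $B\times\PP^N$ is disjoint from $T$, the incidence variety in $V\times(B\times\PP^N)$ is a vector bundle over $B\times\PP^N$. It is therefore irreducible, and it is generically finite over $V$. We now use Hilbert's irreducibility theorem with weak approximation \cite{Eke90}. It gives a point of $V(k)$, lying in all the $\Omega_v$, which defines a nice curve $C$ meeting each $B\times\PP^N$ in a single closed point.

The projection $g:C\to X$ is non-constant, because $C$ is a complete intersection of ample divisors. It satisfies (1). For $v\in S_2$, properties (2) and (3) follow from $\delta'_{i,v}\in n\Pic(C_v)$. For $v\notin S_2$, the divisor $\delta_i$ is itself a combination of split points.
\end{proof}

The next lemma is a form of the fibration method over a curve (compare \cite{Wit12}, \cite{HW16}). We give the proof because we need a bound on the obstruction which does not depend on the curve.

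\begin{lemma}\label{lem:salberger}
Let $p$ be a prime and let $k$ be a number field containing $\mu_p$. Let $C$ be a nice curve over $k$, and let $C^0\subset C$ be the complement of a set $R$ of at most $r$ closed points. Let $a,b\in\cO(C^0)^\times$, let $\pi:\mathcal P\to C^0$ be the Severi--Brauer scheme of the symbol algebra $(a,b)$ of degree $p$, and let $j:\mathcal P\to Y$ be a morphism to a nice variety.

Let $\delta_1,\dots,\delta_m$, with $m=p^r$, be divisors supported on $C^0$ which satisfy \textup{(2)} and \textup{(3)} of Proposition \ref{prop:curve} with $pn$ in place of $n$. Then there are a non-empty subset $I\subset\{1,\dots,m\}$ and $y\in Z_0(\mathcal P)$ such that
\[
\pi_*y=\sum_{i\in I}\delta_i\ \text{ in }\Pic(C),\qquad j_*y\in\CH_0(Y)_{n,S}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: effective local lifts.} Let $\rho:C'\to C$ be the normalisation of $C$ in the \'etale algebra $k(C)[t]/(t^p-a)$. The algebra $(a,b)$ splits over it, so there is a $C^0$-morphism $s:\rho^{-1}(C^0)\to\mathcal P$, and $j\circ s$ extends to $C'$. Let $A$ be a divisor of large degree supported on $C^0$, and put $\Delta_i=\delta_i+pnA$.

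We claim that for all $i$ and $v$ there is an effective 0-cycle $y_{i,v}$ on $\mathcal P_v$ such that $\pi_*y_{i,v}$ is reduced, is linearly equivalent to $\Delta_i$, and avoids any given finite set, with $j_*y_{i,v}\in n\CH_0(Y_v)$ if $v\in S$.

For $v\in S$, write $\Delta_i=pnM$ in $\Pic(C_v)$. By (C4), the image under $s$ of a general member of $|n\rho^*M|$ has the required properties.

For $v\notin S$, the class $\Delta_i$ is congruent modulo $p$ to an effective combination of split points. The degree of this combination can be bounded independently of $v$ and $A$, since for almost all $v$ we may use the points of $\delta_i$. By (C3) and the implicit function theorem, we may replace these points, counted with multiplicity, by distinct nearby split points without changing the class modulo $p$. We lift them to $\mathcal P_v$. The rest of $\Delta_i$ has class $pM$ with $\deg M$ large, and we lift it using a general member of $|\rho^*M|$. This proves the claim.

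For each $v$, we choose the divisors $\pi_*y_{i,v}$ pairwise disjoint and write $\pi_*y_{i,v}=\Delta_i+\dv(\sigma_{i,v})$. The functions $\sigma_{i,v}$ are units at the points of $R$.

\emph{Step 2: the good places.} For $\xi\in R$, choose a uniformiser $t_\xi$ and write $a=a_\xi t_\xi^{\alpha}$ and $b=b_\xi t_\xi^{\beta}$, with $a_\xi$ and $b_\xi$ units at $\xi$. In the Brauer group we have
\begin{equation}\label{eq:symbol}
(a,b)=(a_\xi,b_\xi)+(u_\xi,t_\xi),\qquad u_\xi=(-1)^{\alpha\beta}a_\xi^{\beta}b_\xi^{-\alpha}.
\end{equation}
Let $E_\xi=k(\xi)(u_\xi(\xi)^{1/p})$, a cyclic extension of $k(\xi)$ of degree $1$ or $p$. Put $\Delta_I=\sum_{i\in I}\Delta_i$. Choose a finite set $S'\supset S$, containing the archimedean places and the places above $p$, such that over $\cO_{k,S'}$ the following hold:
\begin{itemize}
\item $C$ has a smooth projective model $\mathcal C$;
\item the closure $\mathcal R$ of $R$ is finite \'etale and disjoint from the closures of the supports of the $\Delta_i$, and the extensions $E_\xi/k(\xi)$ are unramified;
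\item $a$ and $b$ are units on $\mathcal C\setminus\mathcal R$, and near the closure of $\xi$ the functions $a_\xi,b_\xi$ are units and $t_\xi$ is an equation for this closure;
\item $H^0(\mathcal C,\cO(\Delta_I))\to\cO(\mathcal R)$ is surjective for every non-empty $I$.
\end{itemize}
The last condition can be met because $\deg A$ is large. We identify the closed points of $\mathcal R$ with primes of the fields $k(\xi)$, and call such a prime \emph{inert} if it does not split completely in $E_\xi$. For $v\notin S'$, a symbol of two units is trivial over every finite extension of $k_v$. By \eqref{eq:symbol} and Hensel's lemma, we obtain:
\begin{itemize}
\item[($*$)] for $v\notin S'$, a closed point of $C^0_v$ is split unless it reduces to an inert point of $\mathcal R$.
\end{itemize}

\emph{Step 3: the obstruction.} Let $\iota_{i,\xi}$ be the id\`ele of $k(\xi)$ with components $\sigma_{i,v}(\xi)$ above $v\in S'$ and $1$ elsewhere. For each $i$, the Artin symbols of these id\`eles form an element of $\prod_{\xi\in R}\Gal(E_\xi/k(\xi))$, a group of order at most $p^r=m$. Two of the $m+1$ partial products of these elements coincide. So there is a non-empty $I$ such that, for every $\xi$,
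\[
\prod_{i\in I}\iota_{i,\xi}=c_\xi\,N_{E_\xi/k(\xi)}(\lambda_\xi)
\]
for some $c_\xi\in k(\xi)^\times$ and some id\`ele $\lambda_\xi$ of $E_\xi$. Put $\sigma_v=\prod_{i\in I}\sigma_{i,v}$ and $y_v=\sum_{i\in I}y_{i,v}$.

Choose a finite set $S''\supset S'$ outside which the $c_\xi$ and $\lambda_\xi$ are units, and a place $v_0\notin S''$ which splits completely in all the $E_\xi$. In the affine space $R_{E_\xi/k}\mathbb A^1$, the locus where at least two geometric coordinates vanish has codimension at least $2$. Its complement satisfies strong approximation off $v_0$ by \cite[Lemma 1.8]{HW16}. Hence there is $\nu_\xi\in E_\xi^\times$ which is close to $\lambda_\xi$ above $S''$ and which, outside $S''\cup\{v_0\}$, is integral and divisible by no inert prime.

Put $\theta_\xi=c_\xi N_{E_\xi/k(\xi)}(\nu_\xi)$. This element is as close as we wish to $\sigma_v(\xi)$ for $v\in S'$, and to $1$ above $S''\setminus S'$. So it is integral outside $S'\cup\{v_0\}$, and it is a unit at every inert prime outside $S'$.

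\emph{Step 4: the global lift.} Apply strong approximation off $v_0$ to the affine space of those $\sigma\in H^0(C,\cO(\Delta_I))$ with $\sigma(\xi)=\theta_\xi$ for all $\xi\in R$. By the surjectivity in Step 2, we find such a $\sigma$ which is close to $\sigma_v$ for $v\in S'$ and integral outside $S'\cup\{v_0\}$.

The divisor $D=\Delta_I+\dv(\sigma)$ is close to $\pi_*y_v$ for $v\in S'$. Thus it is reduced and supported on $C^0$. Since $\pi$ is smooth, for $v\in S'$ it lifts to an effective 0-cycle on $\mathcal P_v$ close to $y_v$. For $v\notin S'\cup\{v_0\}$, the integral section $\sigma$ vanishes at no inert point, so the points of $D_v$ are split by ($*$). The same is true at $v_0$, above which there is no inert point.

By the Albert--Brauer--Hasse--Noether theorem, the fibre of $\pi$ over each point of $D$ is a projective space. By weak approximation in these fibres, $D$ lifts to $y'\in Z_0(\mathcal P)$ close to $y_v$ for $v\in S$. Then $j_*y'\in\CH_0(Y)_{n,S}$ by (C3). The cycle $y=y'-|I|\,n\,s_*\rho^*A$ has the required properties.
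\end{proof}

\begin{theorem}\label{thm:lift}
Let $p$ be a prime and let $f:Y\to X$ be a morphism of nice varieties over a number field $k\supset\mu_p$, with $\dim X\ge1$. Let $U\subset X$ be the complement of a divisor with $r$ geometric irreducible components. Suppose that $f^{-1}(U)\to U$ is the Severi--Brauer scheme of a symbol algebra $(a,b)$ of degree $p$, with $a,b\in\cO(U)^\times$.

Then there is a finite set $S_0$ of places of $k$ such that, for every finite $S\supset S_0$, every $n\ge1$ and every finite extension $L/k$, the image of
\[
\CH_0(X_L)_{pn,S}\longrightarrow\CH_0(X_L)\big/f_*\bigl(\CH_0(Y_L)_{n,S}\bigr)
\]
is an $\mathbb F_p$-vector space of dimension less than $p^r$.
\end{theorem}

\begin{proof}
Choose $S_0$, containing the archimedean places and the places above $p$, such that $X$ has a smooth projective model over $\cO_{k,S_0}$ and $U$ extends to a fibrewise dense open subset $\mathcal U$ on which $a$ and $b$ are units. Let $w$ be a place of $L$ not above $S_0$. By the moving lemma of Gabber, Liu and Lorenzini \cite[Theorem 2.3]{GLL13}, every 0-cycle on $X_{L_w}$ is rationally equivalent to one whose closure in the model lies in $\mathcal U$. The points of such a cycle are split. So $f_*:\CH_0(Y_{L_w})\to\CH_0(X_{L_w})$ is surjective.

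The generic fibre of $f$ has a closed point of degree $1$ or $p$. Resolving its closure gives a morphism $X'\to Y$ from a smooth projective variety, with $X'\to X$ generically finite of that degree. Pulling back to $X'_L$ and pushing forward to $Y_L$ shows that the image in the statement is killed by $p$.

Now take any $p^r$ elements $z_i$ of $\CH_0(X_L)_{pn,S}$. Apply Proposition \ref{prop:curve} over $L$, with $pn$ in place of $n$. Then apply Lemma \ref{lem:salberger} to $\mathcal P=C^0\times_{X_L}Y_L$ and its projection $j$ to $Y_L$. We obtain a non-empty $I$ with $\sum_{i\in I}z_i\in f_*(\CH_0(Y_L)_{n,S})$. So any $p^r$ elements of the image are linearly dependent.
\end{proof}

\section{Finiteness of the group of locally trivial 0-cycles}

In this section $k$ is a number field. We first prove a statement about arbitrary correspondences.

\begin{theorem}\label{thm:corr}
Let $W$ and $X$ be nice varieties over $k$, with $\dim W\ge1$. Let $\gamma\in\CH_0(X_{k(W)})$ vanish over every extension of $k(W)$ of cohomological dimension at most $1$. Then there are integers $n,c\ge1$ and a finite set $S$ of places of $k$ such that $\gamma_*(\CH_0(W_L)_{n,S})$ has order at most $c$ for every finite extension $L/k$.
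\end{theorem}

\begin{proof}
The class $\gamma$ dies over an algebraic closure of $k(W)$, so it has finite order. It is therefore enough to bound the $p$-primary part of the image, for each prime $p$ dividing this order.

By Lemma \ref{lem:tower}, there is a $p$-tower $k(W)=K_0\subset\dots\subset K_s$ with $\gamma_{K_s}=0$. By resolution of singularities, it comes from morphisms $f_i:W_i\to W_{i-1}$ of smooth projective integral $k$-varieties, with $W_0=W$. Each $W_i$ is nice over the algebraic closure $k_i$ of $k$ in $K_i$. We may arrange that each $f_i$ either is generically finite of degree prime to $p$, or satisfies the hypotheses of Theorem \ref{thm:lift} over $k_{i-1}$. Let $S$ be the set of places of $k$ below the resulting sets $S_0$, and put
\[
G_i=\CH_0(W_i\otimes_kL)_{p^{s-i},S}\otimes\Z_{(p)}.
\]

We claim that the index of $G_{i-1}\cap f_{i*}G_i$ in $G_{i-1}$ is at most a constant $c_0$ independent of $L$. If $f_i$ is generically finite, then $f_i^*G_{i-1}\subset G_i$ and $f_{i*}f_i^*$ is multiplication by a unit of $\Z_{(p)}$, so the index is $1$. Otherwise, $W_{i-1}\otimes_kL$ is a disjoint union of at most $[k_{i-1}:k]$ base changes of $W_{i-1}$ to finite extensions of $k_{i-1}$. We apply Theorem \ref{thm:lift} to each of them.

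Let $H_i$ be the subgroup of those elements of $G_i$ which are push-forwards of elements of $G_s$. Pushing forward $G_i\cap f_{i*}^{-1}(G_{i-1})$ and its subgroup $H_i\cap f_{i*}^{-1}(G_{i-1})$, we get
\[
[G_{i-1}:H_{i-1}]\le c_0\,[G_i:H_i].
\]
Hence $[G_0:H_0]\le c_0^s$. Since $\gamma_{K_s}=0$, we have $\gamma_*H_0=0$ by (C2). So $\gamma_*G_0$ has order at most $c_0^s$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a nice variety over $k$ with property \textup{(P)}. Then there are integers $n',c\ge1$ and a finite set $S$ of places of $k$ such that, for every finite extension $L/k$, the kernel of
\[
A_0(X_L)\longrightarrow\prod_{v\in S}\prod_{w\mid v}\CH_0(X_{L_w})/n'
\]
has order at most $c$. In particular, $\#\Sha_0(X_L)\le c$.
\end{theorem}

\begin{proof}
We may assume that $\dim X\ge1$. Take $q$, $W$ and $\gamma_X$ as in \S\ref{sec:generic}. Theorem \ref{thm:corr} applies to $\gamma_X$ and gives $n$, $S$ and $c$. Put $n'=q!\,n$, and let $z$ be in the kernel.

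Apply Proposition \ref{prop:curve} over $L$, with $Y=U=X_L$. It gives a non-constant morphism $g:C\to X_L$ from a nice curve and a divisor $\delta$ with $g_*\delta=z$, such that $\delta\in n'\Pic(C_w)$ for all $w$ above $S$. The degree of $\delta$ is $0$. By Lemma \ref{lem:lambda}, we have $z\in\gamma_{X*}(\CH_0(W_L)_{n,S})$, and this group has order at most $c$.
\end{proof}

\begin{corollary}\label{cor:MW}
Let $X$ be a nice variety over $k$ with property \textup{(P)}.
\begin{enumerate}
\item For each $d$, the effective 0-cycles of degree $d$ have finite image in $\CH_0(X)$.
\item Let $p$ be a prime. If $A_0(X_v)/p$ is finite for every $v\mid p$, then the $p$-primary part of $A_0(X)$ is finite. This holds if $X$ has smooth, separably rationally connected reduction at the places above $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each $k_v$ has only finitely many extensions of degree at most $d$. By (C3) and compactness, the effective 0-cycles of degree $d$ have finite image in $\prod_{v\in S}\CH_0(X_v)/n'$. So (1) follows from Theorem \ref{thm:main}.

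For (2), it suffices by the same theorem to show that the $p$-primary part of $A_0(X_v)$ is finite for each $v\in S$. By Corollary \ref{cor:generic} this group has finite exponent, so it is finite as soon as $A_0(X_v)/p$ is finite. For archimedean $v$, the latter follows from (C3) and compactness. For finite $v\nmid p$, it follows from the theorem of Saito and Sato \cite{SS10}, combined with Gabber's alterations, that $\CH_0(X_v)/p$ is finite (see \cite{CT11b}). Finally, $A_0(X_v)=0$ at a place of smooth, separably rationally connected reduction, by \cite[Theorem 5]{KS03}.
\end{proof}

Theorem \ref{thm:corr} also gives a relative statement, with no hypothesis on the base.

\begin{corollary}
Let $f:Y\to X$ be a dominant morphism of nice varieties over $k$ whose generic fibre is nice, has property \textup{(P)} and has a 0-cycle of degree $1$. Then $f_*:\Sha_0(Y)\to\Sha_0(X)$ has finite kernel.
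\end{corollary}

\begin{proof}
We may assume that $\dim Y\ge1$. Let $\varepsilon\in\CH_0(Y_{k(X)})$ be the image of a 0-cycle of degree $1$ on the generic fibre. Let $\gamma\in\CH_0(Y_{k(Y)})$ be the class of the generic point of $Y$, minus $\varepsilon_{k(Y)}$. By property (P) for the generic fibre, Theorem \ref{thm:corr} applies to $\gamma$. But $\gamma_*=\mathrm{id}-\varepsilon_*f_*$ is the identity on $\ker f_*$.
\end{proof}

\section{Fibrations in homogeneous spaces}

In this section the ground field $K$ is any field of characteristic $0$. A \emph{del Pezzo variety} is a nice variety of dimension $d\ge2$ with an ample line bundle $H$ such that the anticanonical class is $(d-1)H$. We prove the following result, which contains Theorem \ref{intro:examples}.

\begin{theorem}\label{thm:examples}
\leavevmode
\begin{enumerate}
\item Nice geometrically rational surfaces and del Pezzo varieties have property \textup{(P)}. They have property \textup{(P$^+$)} if they have a 0-cycle of degree $1$.
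\item A nice variety birational to a homogeneous space of a connected linear algebraic group has property \textup{(P$^+$)}.
\item Let $Y\to X$ be a dominant morphism of nice varieties whose generic fibre is nice and has property \textup{(P$^+$)}. If $X$ has property \textup{(P)} or \textup{(P$^+$)}, then so does $Y$.
\end{enumerate}
\end{theorem}

The main ingredient is the next proposition. The use of norms to lift rational equivalences along a fibration goes back to \cite{CTS93}.

\begin{proposition}\label{prop:fibration}
Let $f:Y\to X$ be a dominant morphism of nice varieties whose generic fibre is nice and has property \textup{(P$^+$)}. Then $f_*:\CH_0(Y_F)\to\CH_0(X_F)$ is bijective for every $F\supset K$ with $\cd F\le1$.
\end{proposition}

\begin{proof}
Let $U\subset X$ be a dense open subset over which $f$ is smooth. Let $F'\supset K$ with $\cd F'\le1$, and let $x\in U(F')$. Specialisation to the fibre $Y_x$ along an arc as in Remark \ref{rem:arc} preserves degrees, and it is surjective on $\CH_0$ by Hensel's lemma. Hence $\deg:\CH_0(Y_x)\to\Z$ is bijective.

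Define $s:Z_0(U_F)\to\CH_0(Y_F)$ by sending a closed point to the class of degree $1$ in its fibre. Every 0-cycle $y$ on $f^{-1}(U)_F$ then has class $s(f_*y)$. By (C1), the map $s$ induces an inverse of $f_*$ provided that
\[
s(h_*\dv(\varphi))=0
\]
in the following situation: $h:\Gamma\to X_F$ is a morphism from a connected smooth projective curve, $B=\Gamma\setminus h^{-1}(U_F)$ is finite, and $\varphi$ is a unit at the points of $B$. Put $E=F(\Gamma)$, so that $\cd E\le2$, and let $V$ be the fibre of $f$ over the corresponding point of $U(E)$.

Fix a prime $p$. We claim that there are a finite extension $E'/E$ with $V(E')\ne\emptyset$ and an element $\varphi'\in E'^{\times}$, which is a unit above $B$, such that $N_{E'/E}(\varphi')=\varphi^d$ with $d$ prime to $p$. Granting this, the smooth projective curve with function field $E'$ maps to $Y_F$. The image of $\dv(\varphi')$ is a rationally trivial cycle on $f^{-1}(U)_F$, and its class is $d\cdot s(h_*\dv(\varphi))$. As $p$ is arbitrary, the proposition follows.

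To prove the claim, apply Lemma \ref{lem:tower} to $E$. Over the resulting field, $V$ has a 0-cycle of degree $1$. It then has a rational point, because the Galois group is a pro-$p$ group. So $V$ has a point over a $p$-tower. After shrinking models of this tower, we obtain morphisms
\[
V\longleftarrow Z_l\longrightarrow\dots\longrightarrow Z_0=\Spec E.
\]
Here each $Z_i\to Z_{i-1}$ is either finite \'etale of degree prime to $p$, or a fibrewise dense open subset of a Severi--Brauer scheme of relative dimension $p-1$.

Suppose that we have a finite extension $E'/E$, a point of $Z_{i-1}(E')$, and an element $\varphi'$ as in the claim. We lift these data to $Z_i$. In the \'etale case, choose a point of the fibre of degree prime to $p$, and keep $\varphi'$. In the other case, let $A$ be the algebra of degree $p$ over $E'$ which corresponds to the fibre. If $A$ is split, the point lifts. So assume that $A$ is a division algebra.

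Since $\cd E'\le2$, we have $\varphi'=\operatorname{Nrd}(u)$ for some $u\in A^\times$ \cite[Theorem 12.2]{MS82}. At a place $w$ above $B$ where $A$ remains a division algebra, $u$ is integral, because its reduced norm is a unit. At a place $w$ above $B$ where $A$ splits, $u^{-1}\operatorname{diag}(\varphi',1,\dots,1)$ is a product of commutators in $\GL_p(E'_w)$. By weak approximation in $A$, we may multiply $u$ by a product of commutators of $A^\times$ so that its reduced characteristic polynomial becomes integral at all places above $B$.

Let $E''$ be a maximal subfield of $A$ containing $u$. Then $u$ is a unit above $B$ and $N_{E''/E'}(u)=\varphi'$. As $E''$ splits $A$, the point lifts to $Z_i(E'')$. The claim follows by induction on $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Part (3) follows from Proposition \ref{prop:fibration}.

(1) For surfaces, property (P) is part of \cite[Theorem A]{CT83}. Let $X$ be a del Pezzo variety of dimension $d\ge3$ and degree $q=H^d$. Then $h^0(H)=q+d-1$, and $d-2$ general members of $|H|$ cut out a smooth del Pezzo surface \cite[\S 3.2]{IP99}. In \S\ref{sec:generic}, take for $x_0$ the intersection of $d$ general members.

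Consider the pairs formed by a reduced cycle of degree $q$ imposing independent conditions on $|H|$, and a $(d-2)$-dimensional space of sections vanishing on it. They form a Grassmann bundle over an open subset of $W$. The pairs whose sections cut out a smooth surface form an open subset. It is non-empty, as one sees by taking $q$ general points on a smooth surface section. So the generic effective cycle of degree $q$ lies on a smooth del Pezzo surface $\Sigma\subset X_{K(W)}$. By the case of surfaces, over any field of cohomological dimension at most $1$ it is equivalent to $(H|_\Sigma)^2$, and hence to $x_0$. We conclude by Corollary \ref{cor:generic}. The assertion about (P$^+$) is immediate.

(2) For a smooth geometrically integral variety $V$, write $V^c$ for a nice compactification. Let $V$ be a homogeneous space of a connected linear algebraic group $G$, and let $\cd F\le1$. By the theorems of Steinberg and Springer \cite[III.2.3, III.2.4]{Ser97}, torsors under connected linear groups over $F$ are trivial, and $V(F)\ne\emptyset$. We now work over $F$ and write $V=G/H$. We must show that $A_0(V^c)=0$. By (C1), this holds if any two points of $V(F')$ are rationally equivalent on $V^c_{F'}$, for every finite extension $F'/F$.

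A torus is the quotient of a quasi-trivial torus by a torus, so the quotient map is surjective on $F'$-points. This proves the assertion for tori. The group $G$ has a Borel subgroup over $F$, so it is birational to the product of a torus and an affine space, and $A_0(G^c_{F'})=0$. If $H$ is connected, then $G(F')\to V(F')$ is surjective, so $A_0(V^c)=0$. This proves (2), over every ground field, when the geometric stabilisers are connected.

In general, embed the finite group $\pi=\pi_0(H)$ in some $\GL_m$, and put $V'=(G\times\GL_m)/H$. The map $V'\to V$ is a $\GL_m$-torsor, so $V'$ is stably birational to $V$. The generic fibre of $V'\to\GL_m/\pi$ is a homogeneous space of $G$ with connected geometric stabilisers. By Proposition \ref{prop:fibration},
\[
A_0(V^c)\cong A_0((\GL_m/\pi)^c).
\]
In particular, this group depends only on $\pi$. We show that it vanishes after tensoring with $\Z_{(p)}$, for each prime $p$.

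By restriction and corestriction, we may assume that the absolute Galois group of $F$ is a pro-$p$ group. Then $\pi$ has a Sylow $p$-subgroup $\pi_p$ defined over $F$, and $\GL_m/\pi_p\to\GL_m/\pi$ has degree prime to $p$. So we may assume that $\pi$ is a $p$-group. If it is non-trivial, it has a central subgroup isomorphic to $\mu_p$. Embed $H'=(\pi\times\G_m)/\mu_p$ in some $\GL_{m'}$. The map $\GL_{m'}/\pi\to\GL_{m'}/H'$ is a $\G_m$-torsor, so its source and target are stably birational. Since $\pi_0(H')=\pi/\mu_p$, we conclude by induction on the order of $\pi$.
\end{proof}

\begin{thebibliography}{CRH26}

\bibitem[AK79]{AK79} A.~Altman and S.~Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979).

\bibitem[Blo81]{Blo81} S.~Bloch, \emph{On the Chow groups of certain rational surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981).

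\bibitem[Blo86]{Blo86} S.~Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. \textbf{61} (1986).

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).

\bibitem[CRH26]{CRH26} D.~C-Ramachandran and A.~Hogadi, \emph{Zero cycles on Severi--Brauer flag varieties}, arXiv:2605.20053 (2026).

\bibitem[CT83]{CT83} J.-L.~Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983).

\bibitem[CT00]{CT00} J.-L.~Colliot-Th\'el\`ene, \emph{Principe local-global pour les z\'ero-cycles sur les surfaces r\'egl\'ees}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem[CT11a]{CT11a} J.-L.~Colliot-Th\'el\`ene, \emph{Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, in: Arithmetic Geometry, Lecture Notes in Math. 2009, Springer, 2011.

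\bibitem[CT11b]{CT11b} J.-L.~Colliot-Th\'el\`ene, \emph{Groupe de Chow des z\'ero-cycles sur les vari\'et\'es $p$-adiques}, S\'eminaire Bourbaki, Exp. 1012, Ast\'erisque \textbf{339} (2011).

\bibitem[CTM04]{CTM04} J.-L.~Colliot-Th\'el\`ene and D.~Madore, \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu \textbf{3} (2004).

\bibitem[CTS93]{CTS93} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{Groupe de Chow des z\'ero-cycles sur les fibr\'es en quadriques}, $K$-Theory \textbf{7} (1993).

\bibitem[Eke90]{Eke90} T.~Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, in: S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91, Birkh\"auser, 1990.

\bibitem[Fro98]{Fro98} E.~Frossard, \emph{Groupe de Chow de dimension z\'ero des fibrations en vari\'et\'es de Severi--Brauer}, Compositio Math. \textbf{110} (1998).

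\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[GLL13]{GLL13} O.~Gabber, Q.~Liu and D.~Lorenzini, \emph{The index of an algebraic variety}, Invent. Math. \textbf{192} (2013).

\bibitem[Gro87]{Gro87} M.~Gros, \emph{0-cycles de degr\'e 0 sur les surfaces fibr\'ees en coniques}, J. reine angew. Math. \textbf{373} (1987).

\bibitem[HW16]{HW16} Y.~Harpaz and O.~Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. \textbf{183} (2016).

\bibitem[IP99]{IP99} V.~A.~Iskovskikh and Yu.~G.~Prokhorov, \emph{Fano Varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[KS03]{KS03} J.~Koll\'ar and E.~Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. \textbf{120} (2003).

\bibitem[Lev98]{Lev98} M.~Levine, \emph{Mixed Motives}, Math. Surveys Monogr. 57, Amer. Math. Soc., 1998.

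\bibitem[Mer91]{Mer91} A.~S.~Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{55} (1991).

\bibitem[MS82]{MS82} A.~S.~Merkurjev and A.~A.~Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982).

\bibitem[PS95]{PS95} R.~Parimala and V.~Suresh, \emph{Zero-cycles on quadric fibrations: finiteness theorems and the cycle map}, Invent. Math. \textbf{122} (1995).

\bibitem[SS10]{SS10} S.~Saito and K.~Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann. of Math. \textbf{172} (2010).

\bibitem[Sal88]{Sal88} P.~Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. \textbf{91} (1988).

\bibitem[Ser97]{Ser97} J.-P.~Serre, \emph{Galois Cohomology}, Springer, 1997.

\bibitem[Wit12]{Wit12} O.~Wittenberg, \emph{Z\'ero-cycles sur les fibrations au-dessus d'une courbe de genre quelconque}, Duke Math. J. \textbf{161} (2012).

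\end{thebibliography}

\end{document}
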